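# The order of magnitude of the number of integer polynomials with a non-trivial multiplicative relation among their roots

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The height $H(f)$ of a polynomial is the largest modulus of its coefficients. Let $M_n(H)$ be the set of monic integer polynomials of degree $n$ and height at most $H\ge 3$ whose distinct non-zero roots are multiplicatively dependent. Let $I_n(H)$ be the subset of those irreducible over $\mathbb Q$.

Call an irreducible polynomial *exceptional* if its roots satisfy
$$\alpha^{\mathbf k}:=\alpha_1^{k_1}\cdots\alpha_n^{k_n}=1$$
for some $\mathbf k\in\mathbb Z^n$ whose entries are not all equal. Let $\mathcal E_n(H)$ be the set of exceptional members of $I_n(H)$. Thus $I_n(H)$ consists of $\mathcal E_n(H)$ and the irreducible polynomials whose roots have product $\pm1$. A star denotes the corresponding set without the monic condition.

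### Known results

Dubickas and Sha [DS2] proved
$$H^{n-1}\ll \#M_n(H)\ll H^{n-1}(\log H)^{2n^2-n-1},$$
together with a non-monic analogue and asymptotic formulas for prime $n$. They conjectured that the logarithm can be removed. Their count of degenerate polynomials [DS1] gives $\#\mathcal E_n(H)\gg H^{n/p}$, where $p$ is the least prime factor of $n$.

The conjecture follows from Bhargava's theorem [Bh] that only $O(H^{n-1})$ monic polynomials have Galois group other than $S_n$. The best upper bounds for $\#\mathcal E_n(H)$ that I know of come from the following finer counts by Galois group.

* For primitive $G\ne A_n,S_n$, Bhargava [Bh, Corollary 3] obtains $O(H^{n-2})$ for $n\ge10$, $O(H^{n-3.5})$ for $n\geq 53$, and $O(H^{n-bn/\log^2n})$ with an absolute $b>0$.
* For the *non-elemental* primitive groups (subset actions and product actions), he obtains the exponent $O(\sqrt n\log^2n)$. Ben-Porath [BP] lowered this to $O(\sqrt n)$.
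* For imprimitive groups there are bounds of Widmer [Wi] and of Bary-Soroker, Ben-Porath and Matei [BBM]. For blocks of size two and $n\ge10$, the latter give the exponent $n/2+1-2/n+\varepsilon$.

These results determine the leading term of $\#M_n(H)$ for $n\ge10$. They leave the exponent of $\#\mathcal E_n(H)$ between $n/p$ and $(1-o(1))n$.

### New results

**Theorem 1.** Let $n$ be composite, with least prime factor $p$. There is an absolute constant $n_0$ such that the following hold.

(a) For every $n\ge6$ we have $\#\mathcal E_n(H)\ll H^{n/2}$ and $\#\mathcal E_n^*(H)\ll H^{n/2+1}$.

(b) Suppose that $n$ is even or $n\ge n_0$. If $n\ne p^2$, then
$$\#\mathcal E_n(H)\asymp H^{n/p},\qquad \#\mathcal E^*_n(H)\asymp H^{n/p+1}.$$
If $n=p^2$, the same holds with an extra factor $(\log H)^p$ in the upper bounds.

Some logarithm is needed for $n=4$, where $\#\mathcal E_4(H)\gg H^2\log H$. We do not compute $n_0$, and we do not determine the exponent for odd composite $n<n_0$.

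Let $\nu_n$ be the volume of $\{x\in[-1,1]^{n-1}:|\sum x_i|\le1\}$. For an integer $b\ge2$, let $b_*$ be the least positive integer of which $b$ is a power.

**Theorem 2.** For every $n\ge5$,
$$\#M_n(H)=(2^n+2\nu_n)H^{n-1}+\Big(2^n\sum_{b\ge2}\frac1{b^{n-2}\log b_*}\Big)H^{n-2}\log H+O(H^{n-2}),$$
$$\#M^*_n(H)=(2^{n+1}+2\nu_{n+1})H^n+O(H^{n-1}).$$

The main ingredient is a new way to count polynomials by Galois group.

**Theorem 3.** There is an absolute constant $C$ with the following property. If $G\le S_n$ is primitive and $G\ne A_n,S_n$, then the number of integer polynomials of degree $n$ and height at most $H$, with Galois group $G$ and a given leading coefficient, is
$$\ll_n H^{Cn^{1/3}}.$$
If $G$ is elemental, the number is $\ll_n H^{C\log^2n/\log\log n}$.

For elemental groups this replaces Bhargava's exponent $n-bn/\log^2n$ by a polylogarithmic one.

We apply the $p$-adic determinant method of Heath-Brown [HB] to $(\mathbb P^1)^n/G$, lowering the dimension one step at a time as in [ELV]. We use Salberger's idea [Sa] of allowing several primes and singular reductions. The new point is Lemma 6, which bounds the multiplicities of all subvarieties in terms of $G$. Because of it, a congruence imposed at one step can be reused at every later step.

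The classification of finite simple groups is used only for Theorem 3 and the odd degrees in Theorem 1(b).

## 2. Preliminaries

Implied constants may depend on $n$ and on auxiliary parameters such as $\varepsilon$. We assume throughout that $H$ is large. We use three standard facts.

* For complex polynomials of bounded degree, $H(g_1g_2)\asymp H(g_1)H(g_2)$.
* If $f=a\prod(X-\alpha_i)\in\mathbb Z[X]$, then for every set $I$ of indices, $a\prod_{i\in I}\alpha_i$ is an algebraic integer of modulus $O(H(f))$.
* (Schwartz–Zippel.) A non-zero polynomial of degree $D$ over a field vanishes on at most a fraction $D/\min_i\#X_i$ of a product $\prod X_i$ of finite sets.

**Lemma 4.** The roots of an exceptional polynomial of height at most $H$ satisfy $\alpha^{\mathbf k}=1$ for some non-constant $\mathbf k$ with $\max|k_i|\ll(\log H)^{n-1}$.

*Proof.* The relations of minimal support span the space of all relations over $\mathbb Q$, so one of them is non-constant. Any two relations with this support are proportional. By the theorem of Loxton and van der Poorten (see [DS2, Lemma 2.9]), a multiplicatively dependent family of at most $n$ algebraic numbers of bounded degree and height $O(H)$ satisfies a non-zero relation with exponents $O((\log H)^{n-1})$. Apply this to the roots in the support. ∎

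## 3. A determinant lemma

We recall some standard facts on Chow forms (see [Sam] and [Ko, I.3]). Let $\mathcal C$ be an effective $r$-cycle of degree $d$ in $\mathbb P^N$ over an algebraically closed field. Its Chow form $\Phi(u_0,\dots,u_r)$ has degree $d$ in each of $r+1$ linear forms $u_i$. It vanishes exactly when these have a common zero on $\mathcal C$. If $u_1,\dots,u_r$ cut $\mathcal C$ in the zero-cycle $\sum m_PP$, then
$$\Phi(u_0,\dots,u_r)=c\prod_Pu_0(P)^{m_P},\qquad c\ne0.\tag{1}$$
If $u_1,\dots,u_r$ are general among the forms vanishing at a point $\xi$, then $m_\xi=\operatorname{mult}_\xi\mathcal C$.

For a variety $Z/\mathbb Q$ of pure dimension $r$ and degree $d$, and a prime $\ell$, let $Z_\ell$ be the cycle over $\overline{\mathbb F}_\ell$ of the special fibre of the closure of $Z$. It has dimension $r$ and degree $d$. Its Chow form is the reduction of the primitive integral Chow form of $Z$. Its support has at most $d\ell^r$ points in $\mathbb A^N(\mathbb F_\ell)$, where $\mathbb A^N=\{z_0\ne0\}$.

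We need a version of Salberger's lemma in which the degree may grow slowly, so we include a proof.

**Lemma 5.** Fix $N,u,A,\eta>0$ and let $B$ be large in terms of these. Let $Z\subset\mathbb P^N$ be a $\mathbb Q$-irreducible variety meeting $\mathbb A^N$, of dimension $r\ge1$ and degree $d\le(\log B)^A$. Let $q$ be a product of at most $u$ distinct primes, each at least $B^\eta$. Suppose that $\xi\in\mathbb Z^N$ and $\lambda\ge1$ satisfy
$$\mu_\ell:=\operatorname{mult}_\xi Z_\ell\le d\lambda^{-r}\quad\text{for all }\ell\mid q,\qquad q^\lambda\ge B^{1+\eta}.$$
Then the integer points $z\in Z\cap[-B,B]^N$ with $z\equiv\xi\pmod q$ lie on a hypersurface over $\mathbb Q$ of degree $O(d)$ that does not contain $Z$.

*Proof.* We may assume that there is such a point, so that each $\mu_\ell\ge1$.

*Step 1: a projection.* For linear forms $L=(L_0,\dots,L_r)$ in $z_1,\dots,z_N$, put
$$F(T_0,\dots,T_r)=\Phi(T_0z_0-L_0,\dots,T_rz_0-L_r),$$
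where $\Phi$ is the primitive Chow form of $Z$. Then $F(L(z))=0$ on $Z\cap\mathbb A^N$. We require:

1. $F$ has degree $d$ and non-zero discriminant as a polynomial in $T_0$.
2. For each $\ell\mid q$, the coefficient of $U^{\mu_\ell}$ in $F(L_0(\xi)+U,L_1(\xi),\dots,L_r(\xi))$ is prime to $\ell$.

By (1) and Bertini's theorem, the first condition holds for general $L$ over $\overline{\mathbb Q}$. By (1) for $Z_\ell$, the coefficient in the second is non-zero for general $L$ over $\overline{\mathbb F}_\ell$.

So it suffices to avoid the zeros of at most $u+1$ non-zero polynomials of degree $O(d^2)$ in the coefficients of $L$, each over $\mathbb Q$ or some $\mathbb F_\ell$. Since $\ell\ge B^\eta$, Schwartz–Zippel gives a suitable $L$ with integer coefficients $O(d^2)$.

By condition 1, a general fibre of $(L_1,\dots,L_r)$ on $Z\cap\mathbb A^N$ contains $d$ points with distinct values of $L_0$. Hence the monomials
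$$L_0^iL_1^{j_1}\cdots L_r^{j_r},\qquad 0\le i<d,\tag{2}$$
are linearly independent on $Z$.

*Step 2: weights.* For an integer $c\ge1$, order the exponent vectors $(i,j_1,\dots,j_r)$ with $0\le i<c$ by their weight $j_1+\dots+j_r$. Exactly $c\binom{w+r}r$ have weight at most $w$. So the weight $w_c(t)$ of the $t$-th vector satisfies
$$(r!\,t/c)^{1/r}-r\le w_c(t)\le(r!\,t/c)^{1/r}.\tag{3}$$
Let $K$ be a large integer, and put
$$s=d(Kd)^r,\qquad \Sigma=\sum_{t\le s}(r!\,t/d)^{1/r}\ge Kds/2.$$
Let $\Delta\in\mathbb Z$ be the determinant of the first $s$ monomials (2) evaluated at any $s$ of our points. By (3),
$$\log|\Delta|\le s\log s+(\Sigma+ds)\big(\log(d^2B)+O(1)\big)\le(1+2/K+o(1))\,\Sigma\log B.\tag{4}$$

*Step 3: divisibility.* Fix $\ell\mid q$ and put $U_i=T_i-L_i(\xi)$. By condition 2 and Weierstrass division, every element of $\mathbb Z_\ell[[U_0,\dots,U_r]]$ is congruent modulo $F$ to a series of degree less than $\mu_\ell$ in $U_0$. At our points $F=0$ and all $U_i\in\ell\mathbb Z_\ell$.

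By multilinearity, $\Delta$ is therefore a convergent $\mathbb Z_\ell$-linear combination of determinants formed from $s$ distinct monomials $U_0^iU_1^{j_1}\cdots U_r^{j_r}$ with $i<\mu_\ell$. Hence
$$\operatorname{ord}_\ell\Delta\ge\sum_{t\le s}w_{\mu_\ell}(t)\ge\lambda\Sigma-rs\ge(1-2r/K)\lambda\Sigma.$$
If $\Delta\ne0$, this gives $\log|\Delta|\ge(1-2r/K)(1+\eta)\Sigma\log B$. That contradicts (4) once $K$ is large in terms of $N$ and $\eta$.

So every such $\Delta$ vanishes, and some non-trivial rational combination of the $s$ monomials vanishes at all our points. It has degree $O(d)$ by (3), and it is non-zero on $Z$ by Step 1. ∎

## 4. Counting polynomials with a given Galois group

Let $G\le S_n$. For non-empty $T\subseteq\{1,\dots,n\}$, let $G_T$ be the subgroup fixing every point *outside* $T$. Let $o(T)$ be the number of orbits of $G_T$ on $T$. Put
$$\rho_r=\min_{\emptyset\ne T_1\subsetneq\dots\subsetneq T_r}o(T_1)\cdots o(T_r).$$
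Let $\rho'_r$ be the same minimum over chains with $|T_1|\ge2$.

Degrees in $(\mathbb P^1)^n$ are taken with respect to $\mathcal O(1,\dots,1)$. A *coordinate line* is a curve on which all coordinates but one are constant.

**Lemma 6.** Work over any algebraically closed field. Let $y\in\mathbb A^n$ have distinct coordinates, and let $Gy$ be its orbit under permutation of coordinates. Let $W\subseteq(\mathbb P^1)^n$ be irreducible of dimension $r\ge1$, and put $m(W)=\sum_{y'\in Gy}\operatorname{mult}_{y'}W$. Then
$$\deg W\ge\max(\rho_r,\ r!/|G|)\cdot m(W).$$
If $W$ contains no coordinate line meeting $Gy$, then also $\deg W\ge\rho'_r\,m(W)$.

*Proof.* We may assume $m(W)>0$ and, moving $y$ within its orbit, that $y\in W$. Let $T=T(W)$ be the set of coordinates that are non-constant on $W$. Since the $y_i$ are distinct, $W\cap Gy\subseteq G_Ty$.

Choose a representative $i_O$ of each orbit $O$ of $G_T$ on $T$, and consider the divisor
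$$D=\sum_O\sum_{i\in O}\{x_i=y_{i_O}\}+\sum_{i\notin T}\{x_i=\infty\}.$$
It has class $(1,\dots,1)$ and does not contain $W$. The terms of the second sum do not meet $W$.

At each point of $G_Ty$, the coordinates indexed by $O$ are a permutation of $(y_i)_{i\in O}$. So exactly $o(T)$ components of $D$ pass through that point. Cutting by a hypersurface through a point does not decrease the multiplicity there. Writing $D\cdot W=\sum c_jW'_j$, we obtain
$$\sum c_j\deg W'_j=\deg W,\qquad \sum c_j\,m(W'_j)\ge o(T)\,m(W).$$
Hence some component $W'$ has $m(W')>0$ and
$$\frac{\deg W}{m(W)}\ge o(T)\,\frac{\deg W'}{m(W')}.$$
Also $T(W')\subsetneq T$.

Repeating this gives a flag $W=W_r\supset\dots\supset W_0$ of varieties meeting $Gy$. The last is a point, so $\deg W/m(W)\ge\prod_{j=1}^r o(T(W_j))$. This proves the assertions involving $\rho_r$ and $\rho'_r$.

For the trivial group, $o(T)=|T|$ and $\rho_r=r!$. Thus $\deg W\ge r!\operatorname{mult}_{y'}W$ for each $y'\in Gy$. Summing over $y'$ gives the remaining assertion. ∎

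**Proposition 7.** Let $G\le S_n$ be transitive and let $a\ne0$ be an integer. Let $\Lambda\subset\mathbb Z^n$ be generated by the $G$-orbit of a vector with entries $O((\log H)^{n-1})$; the zero vector is allowed. Put $v=n-\operatorname{rank}\Lambda$. Suppose that $1\ge\theta_1\ge\dots\ge\theta_v>0$ satisfy
$$\theta_r^{-r}\le\begin{cases}\max(\rho_r,\ r!/|G|)&\text{if }\Lambda=0,\\ \rho'_r&\text{if }\Lambda\ne0.\end{cases}$$
Consider the irreducible $f=a\prod(X-\alpha_i)\in\mathbb Z[X]$ of height at most $H$ such that, for some ordering of the roots, the Galois group is $G$ and $\alpha^{\mathbf k}=1$ for all $\mathbf k\in\Lambda$. Their number is
$$\ll_{n,\varepsilon}H^{\theta_1+\dots+\theta_v+\varepsilon},$$
uniformly in $a$ and $\Lambda$.

*Proof.* *Step 1: the quotient.* Let $R_t$ be the module of polynomials over $\mathbb Z[1/n!]$ of degree at most $t$ in each of $x_1,\dots,x_n$. The graded ring $\bigoplus_tR_t^G$ is finitely generated. So for some $e=e(G)\ge1$, the ring $\bigoplus_tR^G_{et}$ is generated by $R_e^G$. The orbit sums of monomials form a basis $1,P_1,\dots,P_N$ of $R_e^G$.

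Over $\mathbb Z[1/(a\,n!)]$, the map
$$\pi=(1:a^eP_1:\dots:a^eP_N):(\mathbb P^1)^n\to\mathbb P^N$$
is then the quotient by $G$ followed by a closed embedding, and $\pi^*\mathcal O(1)=\mathcal O(e,\dots,e)$. The same holds on each fibre, because $|G|$ is invertible. On tuples with distinct coordinates $G$ acts freely, so the quotient map is étale of degree $|G|$ there.

For $f$ as in the statement, $z(f)=\pi(\alpha)$ is a rational point of $\mathbb A^N$ which determines $f$. Each monomial in $R_e$ is a product of $e$ squarefree monomials. By Section 2, $z(f)\in\mathbb Z^N\cap[-B,B]^N$ for some $B\asymp H^e$.

Let $Y$ be the closure of $\{x\in\mathbb G_m^n:x^{\mathbf k}=1\text{ for all }\mathbf k\in\Lambda\}$ over $\mathbb Q$. Then $\pi(Y)$ contains all the $z(f)$. It has dimension $v$, and by Bézout's theorem its degree is $(\log H)^{O(1)}$.

*Step 2: multiplicities.* Let $Z\subseteq\pi(Y)$ be $\mathbb Q$-irreducible of dimension $r\ge1$. Let $\ell>n$ be a prime not dividing $af(0)\operatorname{disc}f$, and let $\xi=z(f)\bmod\ell$. We claim that
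$$\operatorname{mult}_\xi Z_\ell\le(\theta_r/e)^r\deg Z.\tag{5}$$

Let $y$ be the reduction of $\alpha$ at a prime above $\ell$. Its coordinates are finite, distinct and non-zero, and $\pi^{-1}(\xi)=Gy$. Let $X$ be a component of $Z_\ell$ through $\xi$, and let $W_i$ be the components of $\pi^{-1}(X)$. They are permuted transitively by $G$ and have dimension $r$. The projection formula and étaleness give
$$e^r\sum_i\deg W_i=|G|\deg X,\qquad \sum_im(W_i)=|G|\operatorname{mult}_\xi X.$$

The equations $x^{\mathbf k}=1$ for $\mathbf k\in\Lambda$, made multihomogeneous, define a $G$-stable closed subscheme over $\mathbb Z[1/(a\,n!)]$. Its image is closed and contains $Z$, hence contains $X$. So these equations hold on $W_i\cap\mathbb G_m^n$.

If $\Lambda\ne0$, transitivity gives for each $j$ a vector $\mathbf k\in\Lambda$ with $k_j\ne0$. In that case $W_i$ contains no coordinate line meeting $Gy$.

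In both cases Lemma 6 gives $\deg W_i\ge\theta_r^{-r}m(W_i)$. Therefore $\operatorname{mult}_\xi X\le(\theta_r/e)^r\deg X$. Summing over the components of $Z_\ell$, with their multiplicities, proves (5).

*Step 3: the primes.* Fix a small $\eta>0$ and put $\theta_{v+1}=0$. The non-zero integer $af(0)\operatorname{disc}f$ has size $H^{O(1)}$, so it has $O(1)$ prime factors that are at least $H^\eta$. After splitting the polynomials into $O(1)$ classes, we may therefore fix distinct primes
$$\ell_r\in[H^{\theta_r-\theta_{r+1}+\eta},\,2H^{\theta_r-\theta_{r+1}+\eta}],\qquad1\le r\le v,$$
dividing none of the integers $af(0)\operatorname{disc}f$. Put $q_r=\ell_r\cdots\ell_v\ge H^{\theta_r+\eta}$ and $q_{v+1}=1$.

*Step 4: descent.* We prove the following for $r=v,v-1,\dots,0$.

> The points $z(f)$ can be divided into $\ll(\log H)^{O(1)}\prod_{j>r}\ell_j^{\,j}$ sets. Each set lies in one residue class modulo $q_{r+1}$, and on one $\mathbb Q$-irreducible $Z\subseteq\pi(Y)$ of dimension at most $r$ and degree $(\log H)^{O(1)}$.

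For $r=v$, take the components of $\pi(Y)$. Assume the statement for some $r\ge1$. Divide each set into residue classes modulo $\ell_r$. At most $\ell_r^{\,r}\deg Z$ classes are occupied. If $\dim Z<r$, nothing more is needed.

If $\dim Z=r$, apply Lemma 5 to each occupied class, with $q=q_r$, $\lambda=e/\theta_r$, and $\eta/(2e)$ in place of $\eta$. Its hypotheses hold because (5) applies to *every* prime dividing $q_r$, and $q_r^\lambda\ge H^{e(1+\eta)}$. The resulting hypersurface cuts $Z$ in components of dimension $r-1$ and total degree $O((\deg Z)^2)$. This proves the statement for $r-1$.

For $r=0$ each set has at most one point. Finally,
$$\prod_{r\le v}\ell_r^{\,r}\ll H^{\sum_r r(\theta_r-\theta_{r+1})+n^2\eta}=H^{\theta_1+\dots+\theta_v+n^2\eta}.$$
Taking $\eta$ small completes the proof. ∎

## 5. Primitive groups

**Proposition 8.** For each $n\ge4$ there is $\kappa<n/2$ with the following property. The number of exceptional polynomials of degree $n$ and height at most $H$, with primitive Galois group and a given leading coefficient, is $O_n(H^\kappa)$.

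*Proof.* By Lemma 4, at the cost of a factor $(\log H)^{O(1)}$ we may fix the Galois group $G$ and a small non-constant relation $\mathbf k$. Let $\Lambda$ be generated by $G\mathbf k$, and let $h$ be its rank. Every element of $\Lambda$ is a relation.

Suppose first that $G$ is 2-transitive. Then the sum-zero hyperplane in $\mathbb Q^n$ is an irreducible $G$-module. It contains a non-zero vector $\mathbf k-g\mathbf k\in\Lambda$, so $h\ge n-1$. Proposition 7 gives $O(H^{1+\varepsilon})$.

Now suppose that $G$ is not 2-transitive. Jordan's theorem [Wie, Theorem 13.1] says that a primitive group is 2-transitive if $G_T$ is transitive on $T$ for some $T$ with $1<|T|<n$. So $o(T)\ge2$ for all such $T$, and $\rho'_r\ge2^{r-1}$. We may take
$$\theta_r=2^{-1+1/r}\le\tfrac12(1+1/r).$$

We claim that $n\le2^h$. Let $e_i\in\operatorname{Hom}(\Lambda,\mathbb Z)$ be the $i$-th coordinate function, and let $\Gamma$ be the group generated by the differences $e_i-e_j$. It is free of rank at most $h$, and non-zero because $\mathbf k$ is non-constant.

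The condition $e_i-e_j\in2\Gamma$ defines a $G$-invariant equivalence relation on the indices. It has more than one class, since $\Gamma\ne2\Gamma$. By primitivity its classes are points. So the $e_i-e_1$ are distinct in $\Gamma/2\Gamma$, which proves the claim.

Thus $h\ge2$ and $v=n-h<2^h$. Grouping terms dyadically gives $\sum_{r\le v}1/r<h$. Therefore
$$\sum_{r\le v}\theta_r<\frac{v+h}2=\frac n2,$$
and Proposition 7 completes the proof. ∎

**Proof of Theorem 3.** In this proof the implied constants in estimates for exponents are absolute. We may assume that $n$ is large. We use Proposition 7 with $\Lambda=0$.

The non-increasing sequence $\theta_r=\min(1,(|G|/r!)^{1/r})$ is always admissible. If $|G|\le s!$ with $s\ge2$, then $\theta_r\le3s^{s/r}/r$. Splitting the sum at $r=s^2$ gives
$$\sum_{2s<r\le n}\theta_r\ll\sqrt s\log s+\log n,\qquad\text{so}\qquad\sum_{r\le n}\theta_r\ll s+\log n.\tag{6}$$

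By Maróti [Ma, Theorem 1.1], a primitive group of degree $n>24$ satisfies one of the following:

1. $|G|<n^{1+\log_2n}$.
2. $A_m^t\le G\le S_m\wr S_t$, acting on $t$-tuples of $k$-subsets of an $m$-set, where $k\le m/2$ and $n=\binom mk^t$.

In the first case we may take $s\ll\log^2n/\log\log n$, and (6) gives the result. In the second case $kt\ge2$, since $G\not\supseteq A_n$. These groups are non-elemental by definition.

As an abstract group, $S_m\wr S_t$ embeds in $S_{mt}$, so we may take $s=mt$. If $kt\ge3$, then $mt\ll n^{1/3}$, and (6) again suffices.

If $kt=2$, then $G$ acts by graph automorphisms on the $n$ edges of $K_m$ or $K_{m,m}$. We claim that
$$o(T)\ge\tfrac14\min(|T|,\,n-|T|)^{1/2}.\tag{7}$$
Let $U$ be the set of endpoints of edges outside $T$, and $U'$ the set of endpoints of edges in $T$. A vertex of $U$ has $G_T$-orbit of size at most 2. The endpoints of the edges in one $G_T$-orbit form at most two vertex orbits, so they include at most four vertices of $U$. Hence $o(T)\ge|U\cap U'|/4$.

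No edge joins $U\setminus U'$ to $U'\setminus U$, and the graph stays connected when fewer than $m-1$ vertices are removed. So either $|U\cap U'|\ge m-1\ge\sqrt{n/2}$, or one of $U,U'$ contains the other. Since $|U|^2\ge n-|T|$ and $|U'|^2\ge|T|$, (7) follows.

In a chain $T_1\subsetneq\dots\subsetneq T_r$ we have $|T_j|\ge j$ and $n-|T_j|\ge r-j$. So (7), applied for $j<r$, gives
$$\rho_r\ge4^{-r}\lfloor(r-1)/2\rfloor!\ge(cr)^{r/2}$$
with an absolute $c>0$. We may therefore replace $\theta_r$ by $\min(\theta_r,(cr)^{-1/2})$. The terms with $r\le2s$ now sum to $O(\sqrt s)$. As $s\le2m\ll\sqrt n$, (6) bounds the total by $O(n^{1/4}\log n)$. ∎

## 6. Imprimitive groups

Put $\delta=0$ in the monic case and $\delta=1$ in the non-monic case.

If $f$ is irreducible with imprimitive Galois group and $f(\alpha)=0$, choose a minimal field $E$ with $\mathbb Q\subsetneq E\subsetneq\mathbb Q(\alpha)$. Every irrational element of $E$ generates $E$. Put $m=[E:\mathbb Q]$ and $k=n/m$, and say that $f$ has *type* $(m,k)$.

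**Proposition 9.** The number of exceptional polynomials of type $(m,k)$ and height at most $H$ is
$$\ll\begin{cases}H^{m+\delta}&\text{if }k<m,\\ H^{m+\delta}(\log H)^m&\text{if }k=m,\\ H^{k+\delta-1/m+\varepsilon}&\text{if }k>m.\end{cases}$$

All the exponents exceed 1, so by summing over contents we may assume that $f$ has content 1.

Let $g$ be the minimal polynomial of $\alpha$ over $E$. If $\delta=1$, we allow $g$ to be rescaled by an element of $E^\times$. Then $f$ is proportional to $\prod_\sigma\sigma g$, where $\sigma$ runs over the embeddings $E\to\mathbb C$. The polynomial $g$ has $k+\delta$ *free* coefficients: all but the leading one if $\delta=0$, and all of them if $\delta=1$.

A *box* consists of a field $E$ as above, a fractional ideal $\mathfrak b$, and positive reals $B_\sigma=B_{\bar\sigma}$. Put
$$S=\{x\in\mathfrak b:|\sigma x|\le B_\sigma\text{ for all }\sigma\},\qquad V=\frac{\prod_\sigma B_\sigma}{\mathrm N\mathfrak b}.$$
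Let $\lambda_1\le\dots\le\lambda_m$ be the successive minima of $\mathfrak b$ for the norm $\max_\sigma|\sigma x|/B_\sigma$, and put $Y_i=\max(1,1/\lambda_i)$.

By the geometry of numbers, $\#S\asymp Y_1\cdots Y_m$, and $\mathfrak b$ has a basis in which the $i$-th coordinate of every element of $S$ is $O(Y_i)$. The constants depend only on $m$. Non-zero elements of $\mathfrak b$ have norm at least $\mathrm N\mathfrak b$ in modulus, so $\lambda_1^mV\ge1$. Hence, if $S\ne\{0\}$,
$$Y_i\le V^{1/m},\qquad\#S\ll V.\tag{8}$$

**Lemma 10.** There is a family of boxes with $V\ll H$ and $S\neq\{0\}$ such that every $f$ of type $(m,k)$, content 1 and height at most $H$ has a $g$ whose free coefficients lie in one of the sets $S$. Moreover, for integers $j\ge1$,
$$\sum_{\rm boxes}(\#S)^j\ll\begin{cases}H^{m+\delta}&\text{if }j<m+\delta,\\ H^j(\log H)^m&\text{if }j\ge m+\delta.\end{cases}$$

*Proof for $\delta=0$.* Take $\mathfrak b=\mathcal O_E$, and let $B_\sigma$ be the least power of 2 that is at least $H(\sigma g)$. Then $V\ll H$. Since $f$ is irreducible, $S$ contains an irrational element. Number the embeddings so that $B_1\ge\dots\ge B_m\ge1$.

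For any real tuple $B$ with $B_1\ge\dots\ge B_m\ge1$, let $\mathcal F(B)$ be the set of fields $E$, with numbered embeddings and up to isomorphism, for which $(E,\mathcal O_E,B)$ is a box containing an irrational element $x$.

The numbers $x+t$, for integers $0\le t<B_m$, generate $E$ and have distinct minimal polynomials. The coefficient of $X^{m-i}$ in these polynomials is $O(B_1\cdots B_i)$. Therefore
$$\#\mathcal F(B)\ll B_m^{-1}\prod_{i=1}^m(B_1\cdots B_i)\le\min\big(V^{m-1}B_1,\ (V/B_m)^m\big).\tag{9}$$
The last bound uses $B_1\cdots B_i\le V/B_m^{m-i}$ and $1+m(m-1)/2\ge m$.

We claim that, for $1\le N\ll V$,
$$\#\{E\in\mathcal F(B):\#S\ge N\}\ll(V/N)^m.\tag{10}$$
For $0\le\tau\le1$, consider the smaller box $B'_i=B_i^\tau$, with associated $S'$ and $V'$. In $E\otimes\mathbb R$, the region defined by $B$ is covered by $O(V/V')$ translates of the region defined by $B'/2$. Taking differences in the most populated translate gives $\#S'\ge cNV'/V$, with $c=c(m)>0$.

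Put $Q=\max(1,4V/(cN))\ll V/N$. If $V/B_m\le Q$, then (10) follows from (9). Otherwise choose $\tau$ so that $V'/B'_m=(V/B_m)^\tau=Q$. Then $\#S'\ge4B'_m$, while $S'$ contains at most $2B'_m+1$ rational numbers. So $E\in\mathcal F(B')$, and (9) for $B'$ proves (10).

By (8), (9) and (10), with $N$ running over powers of 2,
$$\sum_{E\in\mathcal F(B)}(\#S)^j\ll\sum_{N\ll V}N^j\min\big(V^{m-1}B_1,(V/N)^m\big).$$
If $j<m$, splitting at $N=(V/B_1)^{1/m}$ bounds this by $O(V^m(B_2\cdots B_m)^{-1/m})$. The sum of these bounds over powers of two $V\ll H$ and $B_2,\dots,B_m$ is $O(H^m)$.

If $j\ge m$, the bound is $O(V^j\log H)$. Each $V$ arises from $O((\log H)^{m-1})$ tuples $B$, and the result follows.

*Proof for $\delta=1$.* This argument is in the spirit of the counts of points of fixed degree by Schmidt [Sc] and Gao [Ga].

Let $\mathfrak b$ be generated by the coefficients of $g$, and let $B_\sigma=H(\sigma g)$. Gauss's lemma gives $V\ll H$. Since $g$ is not proportional to a rational polynomial, $\lambda_2\le1$. Rescale $g$ so that $\lambda_1$ and $\lambda_2$ are attained at $1$ and at an irrational $\vartheta$. Then $E=\mathbb Q(\vartheta)$.

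Let $A_1\ge A_2\ge1$ be the powers of 2 with $A_i\le1/\lambda_i<2A_i$. Enlarging each $B_\sigma$ by a factor less than 2, we can arrange that
$$B_\sigma=2^{b_\sigma}\max(A_1,A_2|\sigma\vartheta|)$$
with integers $b_\sigma\ge0$. The enlarged box satisfies
$$\#S\ll A_1A_2^{m-1}\le N:=(A_1A_2)^{m/2}.$$

Write $(1,\vartheta)=\mathfrak b\mathfrak c$ with $\mathfrak c$ integral, and put $D=2^{\sum b_\sigma}\mathrm N\mathfrak c$. Let $c_0X^m+\dots+c_m$, with $c_0>0$, be the primitive minimal polynomial of $\vartheta$. The ideal $(1,\vartheta)$ has norm $1/c_0$, so
$$c_0D\prod_\sigma\max(A_1,A_2|\sigma\vartheta|)=V\ll H.$$
It follows that $|c_i|\ll H/(DA_1^{m-i}A_2^i)$. Since $c_0\ge1$, each of these bounds is $\gg1$, and $N\le A_1^m\ll H$.

Thus, given $A_1$, $A_2$ and $D$, there are $O((H/(DN))^{m+1})$ choices of $\vartheta$. By the divisor bound there are then $O(D)$ choices of $\mathfrak c$ and $(b_\sigma)$. Summing over $D$, there are $O((H/N)^{m+1})$ boxes with given $A_1,A_2$. Hence
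$$\sum_{\rm boxes}(\#S)^j\ll H^{m+1}\sum_{A_1,A_2}N^{j-m-1}.$$
This is $O(H^{m+1})$ if $j\le m$, and $O(H^j\log^2H)$ otherwise. ∎

**Proof of Proposition 9.** Put $j=k+\delta$. A box contributes $O((\#S)^j)$ polynomials, so Lemma 10 settles the cases $k\le m$.

For $k>m$ we use the multiplicative relation. Write $\mathbf k=\mathbf k^+-\mathbf k^-$ for the decomposition into positive and negative parts. The product of $x^{\mathbf k^+}-x^{\mathbf k^-}$ over all non-zero $\mathbf k$ in the range of Lemma 4 is a non-zero symmetric polynomial. Express it in elementary symmetric functions and homogenize. This gives a form $\Psi$ of degree $(\log H)^{O(1)}$ in the coefficients of $f$. It vanishes at all exceptional $f$ of height at most $H$, but not at all monic complex polynomials.

Fix a box. Regard $\Psi(\prod_\sigma\sigma g)$ as a polynomial in the $jm$ integer coordinates of the free coefficients of $g$. It is non-zero, because for complex values of the coordinates the free coefficients of the polynomials $\sigma g$ can be chosen independently. By Schwartz–Zippel and (8), the box contributes
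$$\ll(\log H)^{O(1)}\frac{(\#S)^j}{Y_m}\ll(\log H)^{O(1)}H^{1-1/m}(\#S)^{j-1}$$
exceptional polynomials. Since $j-1\ge m+\delta$, Lemma 10 bounds the total by $H^{j-1/m}(\log H)^{O(1)}$. ∎

**Proof of Theorem 1.** Every type has $m,k\le n/p$, and $m=k=n/p$ only if $n=p^2$. So imprimitive groups contribute $O(H^{n/p+\delta})$, with an extra factor $(\log H)^p$ if $n=p^2$.

For primitive groups we sum over the $O(H^\delta)$ leading coefficients. Proposition 8 gives $O(H^{\kappa+\delta})$ with $\kappa<n/2$. This proves (a), and the upper bounds in (b) for even $n$.

By the proof of Proposition 8, the groups $A_n$ and $S_n$ contribute $O(H^{1+\delta+\varepsilon})$. By Theorem 3, the other primitive groups contribute $O(H^{Cn^{1/3}+\delta})$. For $n\ge n_0$ we have $Cn^{1/3}<\sqrt n\le n/p$, which gives the remaining upper bounds.

For the lower bounds take $f=h(X^p)$, with $h$ of degree $n/p$ and Eisenstein at 2. There are $\gg H^{n/p+\delta}$ such $f$. They are irreducible and have distinct roots with $\alpha_1^p\alpha_2^{-p}=1$. ∎

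For the remark on $n=4$, take $X^4+aX^3+bX^2+acX+c^2$ with $a,b,c$ odd and positive, $c\le\sqrt H$, $a\le H/c$ and $b\le H$. These $\gg H^2\log H$ polynomials are irreducible modulo 2. Their roots satisfy $\alpha_1\alpha_2=\alpha_3\alpha_4=c$.

## 7. Proof of Theorem 2

We keep the notation $\delta$. For $n\ge5$, [DS2, Lemmas 2.2–2.6] give the following counts of polynomials of degree $n$ and height at most $H$.

* The irreducible ones whose roots have product $\pm1$ number $2^{n+\delta}H^{n-1+\delta}+O(H^{n-2+\delta})$.
* Those with a root $\pm1$ number $2\nu_{n+\delta}H^{n-1+\delta}+O(H^{n-2+\delta})$.
* Those with a factor of degree between $2$ and $n-2$ number $O(H^{n-2+\delta})$.

By Theorem 1(a) for composite $n$, and by [DS2, Theorems 1.2(ii) and 1.6(ii)] for prime $n$, the irreducible polynomials with dependent roots number
$$2^{n+\delta}H^{n-1+\delta}+O(H^{n-2+\delta}).\tag{11}$$
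In degree 4, Theorem 1(b) shows that their number is $O(H^{3+\delta})$.

It remains to count the polynomials $f=(b_1X-b_0)g$ with dependent roots, where $g=c_{n-1}X^{n-1}+\dots+c_0$ is irreducible and $\beta=b_0/b_1\ne\pm1$ is in lowest terms. Put $b=\max(|b_0|,|b_1|)\le H$. Then $H(g)\ll H/b$, and each $b$ arises from $O(b^\delta)$ values of $\beta$.

By the bounds just obtained, applied in degree $n-1$, the cases where $g$ itself has dependent roots contribute
$$\ll\sum_bb^\delta(H/b)^{n-2+\delta}\ll H^{n-2+\delta}.\tag{12}$$

In the other cases $\beta\ne0$, and a non-zero power of $\beta$ lies in the group generated by the roots of $g$. Let $\beta_*>1$ be the rational number, not a perfect power, of which $|\beta|$ is an integral power. Taking norms from the splitting field of $g$ shows that
$$|c_0/c_{n-1}|=\beta_*^{\,j}\quad\text{for some integer }j\ne0.\tag{13}$$
Conversely, (13) implies that the roots of $f$ are dependent.

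*The non-monic case.* Given $\beta$ and $j$, there are $O(2^{-|j|}H/b)$ pairs $(c_0,c_{n-1})$ satisfying (13). So each $\beta$ gives $O((H/b)^{n-1})$ polynomials $g$. The total is $O(H^{n-1})$, as in (12). This proves the second formula.

*The monic case.* Here $\beta=\pm b$ with $b\ge2$, and $\beta_*=b_*$. We count all pairs $(\beta,g)$ with $g$ monic that satisfy (13) and $H(f)\le H$. Including the reducible $g$ changes the count by $O(H^{n-2})$, since $f$ then has a factor of degree between $2$ and $n-2$.

The height condition reads
$$b|c_0|\le H,\qquad|c_{i-1}-\beta c_i|\le H\quad(1\le i\le n-2),\qquad|c_{n-2}-\beta|\le H.$$
The first condition and (13) allow $2\lfloor\log(H/b)/\log b_*\rfloor$ values of $c_0$. The middle conditions allow $2H/b+O(1)$ values for each of $c_1,\dots,c_{n-2}$ in turn.

By induction, $|c_i|\le(1-2^{-i-1})H$. So the last condition is automatic for $b\le2^{1-n}H$. Larger $b$ contribute $O(H)$ in total. The number of pairs is therefore
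$$4\sum_{2\le b\le2^{1-n}H}\Big(\frac{\log H}{\log b_*}+O(\log b)\Big)\Big(\frac{2H}b+O(1)\Big)^{n-2}+O(H),$$
which equals
$$2^nH^{n-2}\log H\sum_{b\ge2}\frac1{b^{n-2}\log b_*}+O(H^{n-2}).$$
Adding (11) and the count of polynomials with a root $\pm1$ proves the first formula. ∎
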